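\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Lp}[1]{\|#1\|_{\mathbb L_p}}
\newcommand{\jp}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{subsection}

\begin{document}

\title[Scalar equations with critical Gaussian data]{A tree--free approach to scalar parabolic equations with critical Gaussian data. \\ Stochastic estimates and the limit at fixed coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the spectral gap method from the theory of singular stochastic PDEs, we study the equations $\partial_tu+\beta u\partial_1u=\Delta u-\lambda u^3$, $\lambda\geq 0$, on $\R^d$, $d\geq 2$, with scaling--critical Gaussian initial data. These include the white noise for $d=2$ and the Gaussian free field for $d=4$. The coupling constants are arbitrary and stay fixed when the mollification of the data is removed. For $\lambda=0$, $\beta\neq0$ the solutions converge in probability to a scale invariant non--Gaussian solution which does not depend on the mollifier. For $\lambda>0$ they vanish at a logarithmic rate, and after normalization they converge to a Gaussian field. Its variance is explicit and does not depend on $\beta$ or on the size of the data. As an application we describe the formation of fronts for the Allen--Cahn equation started from the planar white noise.
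\end{abstract}

\keywords{Random initial data, scaling--critical equations, spectral gap inequality}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The Yang--Mills heat flow and scaling--critical random initial data}

Euclidean gauge fields in dimensions three and four are expected to be too rough for classical observables to be evaluated on them. One remedy is to smooth them first by the Yang--Mills heat flow. In the DeTurck gauge this flow has the schematic form
\begin{equation}\label{class}
\partial_tA=\Delta A+A\,\partial A+A^3 ,
\end{equation}
and one has to solve it with a Gaussian distribution as the initial condition.

Equations (\ref{class}) are invariant under $A\mapsto\mu A(\mu^2t,\mu x)$. Suppose the covariance of the data is homogeneous of degree $-2\alpha$ at short distances. Then the nonlinearity is weak at small scales exactly when $\alpha<1$. The free field in three dimensions, for which $\alpha=\frac12$, was treated in \cite{CC,CCHS}. Chevyrev and Mirsajjadi proved local well--posedness in the whole range $\alpha<1$ in \cite{CM1}, and returned to the subcritical problem with spectral gap methods in \cite{CM2}. The critical value $\alpha=1$ corresponds to the free field in four dimensions and to the white noise in two dimensions. It is left open in \cite{CM1}, where it is pointed out that the answer should depend on the structure of the nonlinearity.

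The existing results at the critical value concern weak coupling. For the planar Allen--Cahn equation with white noise data mollified at scale $\e$, Gabriel, Rosati and Zygouras \cite{GRZ} obtained a Gaussian limit when the cubic term is multiplied by a small multiple of $1/\log\e^{-1}$. Castillo and Dunlap \cite{CD} removed the smallness condition and allowed more general reaction terms, but kept the logarithmic attenuation. Subcritical data for this equation were studied by Hairer, L\^e and Rosati \cite{HLR}, and supercritical data by Piernot and Ying \cite{PY}.

The related critical problems that we know to have been treated at fixed coupling are linear or can be linearized. Examples are diffusion in a weak log--correlated potential \cite{ABK}, and the potential Burgers equation, which the Cole--Hopf transform reduces to Gaussian multiplicative chaos (see \cite{FLR}).

\subsection{The scalar equations and the spectral gap approach}

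Up to a rotation, every scalar equation of the form (\ref{class}) reads
\begin{equation}\label{eq}
\partial_tu+\beta u\partial_1u=\Delta u-\lambda u^3 .
\end{equation}
We assume $\lambda\geq0$, since otherwise even constant data blow up. In this paper we determine the limit at the critical value for all these equations, in all dimensions $d\geq2$ and at any fixed coupling. There are two regimes.

If $\lambda=0$ and $\beta\neq0$, the mollified solutions converge without any renormalization. The limit attains the rough data, is scale invariant in law and is not Gaussian (Theorem \ref{mainA}). If $\lambda>0$, the solution is asymptotically Gaussian with variance $(6\lambda t\log(t/\e^2))^{-1}$, whatever the size of the data (Theorem \ref{mainB}). For $d=2$, $\beta=0$ this removes the attenuation used in \cite{GRZ,CD}. It also carries the description of front formation in \cite{HLR} over to the white noise itself (Corollary \ref{front}).

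Our method comes from the tree--free stochastic estimates of Linares, Otto, Tempelmayr and Tsatsoulis \cite{LOTT}, as applied by Sevostyanov \cite{S} to the 3D Yang--Mills Langevin dynamic. There the expectations are fixed by symmetry and renormalization. The fluctuations are bounded by the spectral gap inequality, using the fact that a Malliavin derivative behaves better than the quantity which is differentiated.

In \cite{LOTT,S} this is done inductively for the components of a model. At the critical value all Picard iterates have the same homogeneity, so no finite model is available. We therefore apply the method to the solution itself, and replace the induction by estimates which close on themselves.

For $\lambda=0$ the estimates close because Galilean invariance expresses the total mass of the Malliavin derivative through the solution. To prove convergence we observe that the difference of the potentials of two solutions is almost a martingale along a diffusion. Gaussian concentration shows that this diffusion has many opportunities to be stopped where the difference does not exceed a deterministic level by much. For $\lambda>0$ the expected mass of the Malliavin derivative serves as a running coupling constant, and it controls the solution from both sides.

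Several ingredients are borrowed. Heat kernel bounds for the Malliavin derivative of the Allen--Cahn solution are used in \cite{CD,PY}. We also use Oleinik's inequality \cite{Ol} and a stationary form of Schonbek's Fourier splitting \cite{Sch}. The idea of finding many good scales around every point is familiar from the theory of the Liouville metric \cite{GM}.

The proofs rely on the comparison principle, and they do not cover systems such as the Yang--Mills flow. Uniqueness in Theorem \ref{mainA} means independence of the mollification.

The paper is organized as follows. In Section \ref{setting} we introduce the mollified problem and state the results. Section \ref{tools} collects Gaussian and functional inequalities. For $\lambda=0$ the stochastic estimates are proved in Section \ref{estA} and the convergence in Section \ref{convA}. Sections \ref{estB} and \ref{convB} do the same for $\lambda>0$.

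\section{The equations with mollified data}\label{setting}

In this section we define the critical field, construct the solutions with mollified data together with their linearizations, and formulate the results.

\subsection{Scale invariance and the critical Gaussian field}

Fix $d\geq2$ and put
$$
(f,h)_*=\int fh\quad{\rm if}~d=2,\qquad (f,h)_*=\iint\frac{f(x)h(y)}{|x-y|^2}dxdy\quad{\rm if}~d\geq3,
$$
and $\|f\|_*^2=(f,f)_*$. Let $X$ be the centered Gaussian distribution on $\R^d$ with $\E X(f)X(h)=(f,h)_*$. It is stationary, and $\mu X(\mu\,\cdot)$ has the law of $X$ for $\mu>0$. For $d=4$ it is a multiple of the free field.

A mollifier is an even function $\rho\in C_0^\infty(\R^d)$ with $\rho\geq0$ and $\int\rho=1$. We write $\rho^\e=\e^{-d}\rho(\cdot/\e)$.

Let $G_t$ be the kernel of $e^{t\Delta}$, and let $k_t$ be the probability density proportional to $e^{-|x|/\sqrt t}$. We shall use that
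$$
|\nabla k_t|\leq t^{-1/2}k_t,\qquad |\nabla^jG_t|\lesssim t^{-j/2}k_t,\qquad G_s*k_t\lesssim k_t\quad{\rm for}~s\leq t.
$$
We put $\jp x=(1+|x|^2)^{1/2}$. The norms $\|\cdot\|_{L_q}$ refer to $\R^d$, and the norms $\Lp{\cdot}$ to the probability space. Estimates containing $p$ are claimed for all $2\leq p<\infty$, with constants depending on $p$.

\subsection{The solutions and their linearizations}

The Malliavin derivative $DF$ of a functional $F(X)$ is regarded as a function on $\R^d$, so that the derivative of $F$ in a Cameron--Martin direction $\upsilon$ is $\int\upsilon DF$.

\begin{lemma}\label{smooth}
For $g,\e>0$ equation (\ref{eq}) with $u(0)=g\rho^\e*X$ almost surely has a unique smooth solution $u=u^\e$ which is $O(\jp x^{1/2})$ on bounded time intervals. It is stationary in $x$. The solution and its derivatives have moments of all orders, locally uniformly in $t\geq0$. Moreover,
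$$
Du(t,x)=g\rho^\e*q_\bullet(t,x),
$$
where the convolution acts on the lower index, and
\begin{equation}\label{lin}
\partial_tq_y+\beta\partial_1(uq_y)=\Delta q_y-3\lambda u^2q_y,\qquad q_y(0)=\delta_y .
\end{equation}
\end{lemma}

\begin{proof}
By Fernique's theorem $A=\sup\jp x^{-1/2}|u(0,x)|$ has all moments, and so do the similar suprema for the derivatives of $u(0)$. On $[0,T]$ the function
$$
A\big((1+|\beta|AT)^4+|x|^2\big)^{1/4}+(|\beta|A^2+2dA)t
$$
is a supersolution, and its negative is a subsolution. Approximate the data by bounded functions and apply local parabolic estimates. This gives a solution whose derivatives are bounded by polynomials in $\jp x$ and in the above suprema.

The difference $w$ of two solutions satisfies an equation of the form (\ref{lin}), with drift $O(\jp x^{1/2})$ and nonnegative absorption. By the Kato and Gronwall inequalities, $\int|w(t)|\jp x^{-N}$ is bounded by a multiple of its initial value for every large $N$. This gives uniqueness for (\ref{eq}) and for (\ref{lin}). It also allows one to pass to the limit in difference quotients along Cameron--Martin directions.
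\end{proof}

The function $q_y(t,\cdot)\geq0$ is the density of the diffusion which starts at $y$, has drift $\beta ue_1$ and is killed at rate $3\lambda u^2$. Define
$$
W_y(t)=\int q_y(t,x)dx\leq1,\qquad M(t,x)=\int q_y(t,x)dy .
$$
For fixed $\e$ one has $\|Du(t,x)\|_*\lesssim M(t,x)$. The deterministic Lemmas \ref{Gal} and \ref{kern} below show that $M(t,x)$ has all moments. Hence $u(t,x)$ belongs to all Malliavin--Sobolev classes of first order (see \cite{Bog}, Chapter 5).

The map $u\mapsto-u(t,-x)$ preserves both (\ref{eq}) and the law of the data. Therefore
\begin{equation}\label{sym}
\E u(t,x)=\E u(t,x)^3=0 .
\end{equation}
The expectation of $u^2$ does not depend on $x$, so it is annihilated by $\partial_1$. This is why no counter term appears below.

\subsection{The main statements}

\begin{theorem}\label{mainA}
Let $d\geq2$, $\lambda=0$, $\beta\neq0$ and $g>0$. When $\e\to0$, the solutions $u^\e$ converge in probability in $C^\infty((0,\infty)\times\R^d)$ to a solution $u$ of (\ref{eq}). It does not depend on $\rho$ and has the following properties.

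(i) $u(t)\to gX$ when $t\to0$. More precisely, for $\varphi\in C_0^\infty(\R^d)$ and $t\leq1$,
$$
\Big\|\int\varphi\,\big(u(t)-gG_t*X\big)\Big\|_{\mathbb L_p}\lesssim t^{1/5}.
$$

(ii) $u$ is stationary in $x$ and has moments of all orders. For every $\mu>0$ the field $\mu u(\mu^2t,\mu x)$ has the law of $u$.

(iii) For every $t>0$ the field $u(t,\cdot)$ is not Gaussian.
\end{theorem}

Let $\Psi_t(x)$ be the field $(G_t*X)(\sqrt tx)$ divided by its standard deviation. Its law does not depend on $t$, and we write $\Psi=\Psi_1$. For $d=2$ its covariance is $e^{-|x-y|^2/8}$.

\begin{theorem}\label{mainB}
Let $d\geq2$, $\lambda>0$, $\beta\in\R$ and $g>0$. When $t/\e^2\to\infty$,
\begin{equation}\label{limB}
\big(6\lambda t\log(t/\e^2)\big)^{1/2}\,u^\e(t,\sqrt t\,\cdot)\longrightarrow\Psi
\end{equation}
in law in $C(\R^d)$, and all joint moments converge. If $d\geq3$, the difference between the left hand side and $\Psi_t$ tends to zero in $\mathbb L_p$ at every point.
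\end{theorem}

\begin{corollary}\label{front}
Let $w^\e$ solve $\partial_tw=\Delta w+w-w^3$ with $w^\e(0)=g\rho^\e*X$. Let $T_\e$ be the larger root of $e^{2T}=12\,T\log\e^{-1}$. Then for every $t\in\R$, when $\e\to0$,
$$
w^\e(T_\e+t,\sqrt{T_\e}\,x)\longrightarrow\frac{e^t\Psi(x)}{\sqrt{1+e^{2t}\Psi(x)^2}}
$$
in the sense of finite--dimensional distributions.
\end{corollary}

\section{Analytic tools}\label{tools}

In this section we recall the Gaussian inequalities that we need. We also introduce norms which detect the scale of a Malliavin derivative.

\subsection{Gaussian inequalities}

The following facts are standard (see \cite{Bog}, Chapter 5, and \cite{NP}, Chapter 2). The first is the spectral gap inequality
\begin{equation}\label{SG}
\Lp{F-\E F}\lesssim\big\|\|DF\|_*\big\|_{\mathbb L_p}.
\end{equation}
Projection onto the first chaos gives
\begin{equation}\label{low}
\Var F\geq\|\E DF\|_*^2 .
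\end{equation}
If $\|DF\|_*\leq L$ almost surely, then for $r>0$
\begin{equation}\label{conc}
\P(F\leq\E F-r)\leq e^{-r^2/2L^2}.
\end{equation}
Finally, let $|DF|\leq f$ and $|DF'|\leq h$ with deterministic $f,h$. Then the Ornstein--Uhlenbeck representation of the covariance yields
\begin{equation}\label{cov}
|{\rm Cov}(F,F')|\leq(f,h)_* .
\end{equation}

\subsection{Norms associated to a scale}

Let $q,q'>1$ and $\frac1q+\frac1{q'}=2-\frac2d$. Then $|(f,h)_*|\lesssim\|f\|_{L_q}\|h\|_{L_{q'}}$. This is the H\"older inequality if $d=2$ and the Hardy--Littlewood--Sobolev inequality if $d\geq3$. Taking $q=q'$ and applying the H\"older inequality once more, we get for all $t$ and $x$
\begin{equation}\label{wt}
\|f\|_*^2\lesssim\frac1t\int\frac{f(y)^2}{k_t(x-y)}dy .
\end{equation}

Fix $P=20(d+1)$ and $\kappa=1/(4dP)$. Define
$$
\frac1{q_\pm}=1-\frac{1\mp2\kappa}d,\qquad\|f\|_{(s)}=s^{-\kappa}\|f\|_{L_{q_+}}+s^\kappa\|f\|_{L_{q_-}} .
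$$
The choice $q=q_+$, $q'=q_-$ gives
\begin{equation}\label{orth0}
|(f,h)_*|\lesssim(s/t)^\kappa\|f\|_{(s)}\|h\|_{(t)},\qquad s\leq t.
\end{equation}
Consequently,
\begin{equation}\label{orth}
\|f\|_*\lesssim\|f\|_{(s)},\qquad\Big\|\sum_jf_j\Big\|_*^2\lesssim\sum_j\|f_j\|_{(4^{-j})}^2 .
\end{equation}
Now let $\|f\|_{L_1}\leq At^{1/2}$ and $\|f\|_{L_\infty}\leq Bt^{(1-d)/2}$, where $B\leq A$ and $t\leq s$. Since $1-1/q_\pm\geq\frac1{2d}$, interpolation gives
\begin{equation}\label{interp}
\|f\|_{(s)}\leq2(s/t)^\kappa A\,(B/A)^{\frac1{2d}} .
\end{equation}

Convolution with $\rho^\e$ increases none of the norms $\|\cdot\|_*$, $\|\cdot\|_{L_q}$, $\|\cdot\|_{(s)}$. We therefore omit this convolution, and the factor $g$, when we bound Malliavin derivatives from above.

\section{Stochastic estimates in the case $\lambda=0$}\label{estA}

In this section and in the next one $\lambda=0$. After multiplying $u$ by a constant we may assume that $\beta=1$. We write $u=u^\e$, and no constant depends on $\e$ or $\rho$.

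We first estimate local averages of $|u|$. Then we construct a maximal function which dominates $u$ as well as its own Malliavin derivative. Finally we estimate a potential of the nonlinear part of $u$.

\subsection{Galilean invariance and moment estimates}

Put $Q_t\varphi(y)=\int q_y(t,x)\varphi(x)dx$. This is the derivative of $\int\varphi u(t)$ with respect to the data.

\begin{lemma}\label{Gal}
One has $M=1-t\partial_1u$, and hence $\partial_1u\leq1/t$. If $\varphi\geq0$ is Lipschitz and decays exponentially together with its gradient, then
\begin{equation}\label{mass}
\|Q_t\varphi\|_{L_\infty}\leq\|\varphi\|_{L_\infty},\qquad\|Q_t\varphi\|_{L_1}=\int\varphi+t\int u(t)\,\partial_1\varphi .
\end{equation}
\end{lemma}

\begin{proof}
The solution with data $u(0)+c$ is $c+u(t,x-cte_1)$. Differentiating at $c=0$ gives the formula for $M$, and $M\geq0$. The first bound in (\ref{mass}) holds because $q_y(t,\cdot)$ is a probability density. The second follows from $\|Q_t\varphi\|_{L_1}=\int\varphi M(t)$.
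\end{proof}

Define the local amplitude
$$
a(t,x)=1+\sqrt t\,(k_t*|u(t)|)(x).
$$
Its derivative satisfies $|Da(t,x)|\leq\sqrt t\,Q_t[k_t(x-\cdot)]$. By (\ref{mass}) it has $L_1$ norm $\lesssim\sqrt t\,a(t,x)$ and $L_\infty$ norm $\lesssim t^{(1-d)/2}$. Thus (\ref{interp}) gives
\begin{equation}\label{Da}
\|Da(t,x)\|_{(s)}\lesssim(s/t)^\kappa a(t,x)^{1-\frac1{2d}},\qquad t\leq s.
\end{equation}

\begin{proposition}\label{moma}
For all $t>0$ and $x\in\R^d$ one has $\Lp{a(t,x)}\lesssim1$.
\end{proposition}

\begin{proof}
Let $e(t)=\E u(t,0)^2$ and $F=(G_{t/2}*u(t))(0)$. By stationarity $e'=-2\E|\nabla u|^2$. Integrating the inequality $1-e^{-t|\zeta|^2}\leq t|\zeta|^2$ against the spectral measure of $u(t)$, we obtain
$$
e-\E F^2\leq t\,\E|\nabla u|^2=-te'/2 .
$$
By (\ref{mass}), $\E\|Q_tG_{t/2}\|_{L_1}^2\lesssim1+te$. We apply (\ref{sym}), (\ref{SG}) and (\ref{interp}) to $\sqrt tF$ and get $t\,\E F^2\lesssim(1+te)^{1-\frac1{2d}}$. Hence $y=te$ satisfies
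$$
ty'\leq-y+C(1+y)^{1-\frac1{2d}},\qquad y(0)=0 .
$$
It follows that $y\lesssim1$, and so $\E a\lesssim1$. Now (\ref{SG}) and (\ref{Da}) yield $\Lp a\lesssim1+\Lp a^{1-\frac1{2d}}$. The norm is finite by Lemma \ref{smooth}, so it is bounded.
\end{proof}

\subsection{Pointwise estimates}

Let $\varpi_s$ be the probability density proportional to $(1+|y|/\sqrt s)^{-d-1}$, and put
$$
R(s,x)=\Big(\frac1s\int_0^s\big(\varpi_s*a(t)^P\big)(x)\,dt\Big)^{1/P}.
$$
Note that $1\leq R(s,x)\lesssim R(4s,x)$.

\begin{proposition}\label{max}
One has $\Lp{R(s,x)}\lesssim1$ and $\|DR(s,x)\|_{(s)}\lesssim R(s,x)$. For all $t\leq s$ and $y\in\R^d$,
\begin{equation}\label{ptw}
\sqrt t\,|u(t,y)|\lesssim R(s,x)^2\Big(\frac st\Big)^{\frac1{10}}\Big(1+\frac{|y-x|}{\sqrt s}\Big)^{\frac1{10}}.
\end{equation}
In particular, $\Lp{u(t,x)}\lesssim t^{-1/2}$.
\end{proposition}

\begin{proof}
Write $R^P=\int a^Pd\pi$, where $\pi$ is a probability measure on $(0,s)\times\R^d$. The moment bound follows from Proposition \ref{moma}. By (\ref{Da}) and the H\"older inequality,
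$$
\|DR\|_{(s)}\lesssim R^{1-P}\int a^{P-\frac1{2d}}(s/t)^\kappa d\pi\leq R^{1-\frac1{2d}}\Big(\int(s/t)^{1/2}d\pi\Big)^{\frac1{2dP}}\lesssim R .
$$

In proving (\ref{ptw}) we may rescale and translate so that $t=1$ and $y=0$. Let
$$
B^P=\int_{1/2}^1\int a(r,z)^P(1+|z|)^{-d-1}dzdr .
$$
Comparing the weights we find $B^P\lesssim s^{1+d/2}(1+|x|/\sqrt s)^{d+1}R(s,x)^P$. By the choice of $P$ it is enough to show that $|u(1,0)|\lesssim B^2$. By the symmetry $u\mapsto-u(t,-x)$ only the upper bound is needed.

Write $z=(z_1,z')$. For $\frac12\leq r\leq1$ put
$$
\phi(r,z_1)=\frac{\jp{z_1}}{2-r},\qquad V(r,z')=\max_{z_1}\big(u(r,z_1,z')-\phi(r,z_1)\big).
$$
The maximum exists because $u$ grows sublinearly. At a maximizer $|\partial_1u|\leq(2-r)^{-1}$ and $\partial_1^2u\leq1$. If $V>0$, then $u>0$ at this point, and
$$
(\partial_r-\Delta_{z'})(u-\phi)=\partial_1^2u-u\partial_1u-\frac\phi{2-r}\leq1+V .
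$$
Therefore $e^{-r}(1+V_+)$ is a subsolution of the heat equation in $(r,z')$, in the viscosity sense. The local maximum estimate for nonnegative subsolutions holds with any positive exponent (see \cite{Li}). With the exponent $\frac12$ it gives
\begin{equation}\label{mv}
u(1,0)\leq1+V_+(1,0)\lesssim\Big(\int_{1/2}^1\int_{|z'|\leq1}(1+V_+)^{1/2}dz'dr\Big)^2 .
\end{equation}

Suppose that $V(r,z')>0$, and let $h$ be the value of $u$ at a maximizer $\bar z_1$. Then $h\geq V$ and $h\geq\jp{\bar z_1}/2$. Since $\partial_1u\leq2$, on the interval $[\bar z_1-h/4,\bar z_1]$ we have $u\geq h/2$ and $\jp{z_1}\leq3h$. Hence
$$
V_+(r,z')^{1/2}\lesssim\int|u(r,z_1,z')|\,\jp{z_1}^{-3/2}dz_1 .
$$
The weight $\omega=\jp{z_1}^{-3/2}1_{|z'|\leq1}$ satisfies $\omega\lesssim k_r*\omega$. So the integral in (\ref{mv}) is at most a constant times $\int_{1/2}^1\int a\omega\,dzdr$. Since $(d+1)/P<\frac12$, this is $\lesssim B$ by the H\"older inequality.
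\end{proof}

\subsection{Estimates for the potential}

By the Duhamel formula,
\begin{equation}\label{pot}
u(s)=G_s*u(0)+\partial_1J(s),\qquad J(s)=-\frac12\int_0^sG_{s-r}*u(r)^2dr .
\end{equation}
The expectation of $J$ is not bounded uniformly in $\e$. However, it does not depend on $x$, and $|\partial_s\E J|\lesssim1/s$. The next proposition controls the fluctuations of $J$ and shows that they decorrelate at distances much larger than $\sqrt s$.

\begin{proposition}\label{potest}
For $K\geq1$,
\begin{equation}\label{DJ}
\Big\|\int k_{K^2s}(x-y)\,|DJ(s,y)|\,dy\Big\|_{(s)}\lesssim R(s,x)^4K^{-2/5}.
\end{equation}
Moreover,
\begin{equation}\label{momJ}
\Lp{J(s,x)-\E J(s,x)}+\sqrt s\,\Lp{\nabla J(s,x)}\lesssim1 .
\end{equation}
\end{proposition}

\begin{proof}
Let $x=0$, $R=R(s,0)$ and $\Theta_K=\int_0^sQ_r[k_{K^2s}|u(r)|]dr$. By (\ref{ptw}),
$$
k_{K^2s}|u(r)|\lesssim R^2K^{\frac1{10}}r^{-\frac12}(s/r)^{\frac1{10}}k_{4K^2s}.
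$$
By (\ref{mass}) and (\ref{ptw}), the function $Q_rk_{4K^2s}$ has $L_1$ norm $\lesssim R^2$ and $L_\infty$ norm $\lesssim K^{-d}s^{-d/2}$. Integrating in $r$ we get
$$
\|\Theta_K\|_{L_1}\lesssim R^4K^{\frac1{10}}s^{\frac12},\qquad\|\Theta_K\|_{L_\infty}\lesssim R^4K^{\frac1{10}-d}s^{\frac{1-d}2}.
$$
Hence $\|\Theta_K\|_{(s)}\lesssim R^4K^{-2/5}$ by (\ref{interp}). Since
$$
DJ(s,y)=-\int_0^sQ_r[G_{s-r}(y-\cdot)u(r)]dr
$$
and $G_{s-r}*k_{K^2s}\lesssim k_{K^2s}$, this proves (\ref{DJ}).

To prove (\ref{momJ}), split the integral in (\ref{pot}) at $r=s/2$. The part $r>s/2$ and its gradient are estimated directly by $\Lp{u(r)^2}\lesssim1/r$. For the part $r<s/2$, and for $\sqrt s$ times its gradient, the Malliavin derivative is bounded by a multiple of $\Theta_1$. It remains to apply (\ref{SG}) and to note that the gradient is centered by stationarity.
\end{proof}

\section{Convergence in the case $\lambda=0$}\label{convA}

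In this section we prove Theorem \ref{mainA}. We compare the solutions $u$ and $u'$ obtained from the same $X$ with the mollifications $(\rho,\e)$ and $(\rho',\e')$. Objects associated to $u'$ carry a prime. Put
$$
H=J-J',\qquad\bar u=\tfrac12(u+u'),\qquad z(t)=G_t*(u(0)-u'(0)).
$$
Then
\begin{equation}\label{H}
u-u'=z+\partial_1H,\qquad\partial_tH+\bar u\,\partial_1H=\Delta H-\bar uz .
\end{equation}
We shall show that $H$ is asymptotically deterministic.

\subsection{Good scales}

Fix $\eta>0$ and an integer $n\geq1$. Let $s_j=4^{-j}$, and let $c_j$ be a median of the random variable $H(s_j,0)$. Choose $c$ so that each of the inequalities $c_j\leq c$ and $c_j\geq c$ holds for at least $n/2$ indices $j\in\{1,\ldots,n\}$. Put
$$
R_j(x)=R(s_{j-1},x)+R'(s_{j-1},x).
$$
Given $\Lambda,K\geq2$, we call $j\in\{1,\ldots,n\}$ \emph{good for $x$} if two conditions hold: $R_j(x)\leq\Lambda$, and $H(s_j,\cdot)\leq c+\eta$ on at least $\frac1{20}$ of the volume of the ball $B(x,K\sqrt{s_j})$.

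\begin{proposition}\label{good}
There are $\Lambda$ and $K$, depending only on $d$, $g$ and $\eta$, with the following property. For each $x$, with probability at least $1-8^{-dn}$, at least $n/20$ indices are good for $x$.
\end{proposition}

\begin{proof}
Let $\chi(r)=\min\{1,(1-r)_+\}$ and $\theta_j=\chi(2\log R_j(x)/\log\Lambda-1)$. Then $\theta_j=1$ if $R_j(x)\leq\sqrt\Lambda$, and $\theta_j=0$ if $R_j(x)\geq\Lambda$. Let $U_j$ be the average of $\chi((H(s_j,\cdot)-c_j)/\eta)$ over $B(x,K\sqrt{s_j})$. Consider
$$
S=\sum_{j\leq n:\ c_j\leq c}\theta_jU_j .
$$
By stationarity $\E U_j\geq\frac12$. For large $\Lambda$ we have $\P(R_j(x)>\sqrt\Lambda)\leq\frac1{10}$, and then $\E S\geq n/5$.

Proposition \ref{max} and (\ref{DJ}) give the deterministic bound
$$
\|D(\theta_jU_j)\|_{(s_j)}\lesssim\delta:=\frac1{\log\Lambda}+\frac{\Lambda^4}{\eta K^{2/5}} .
$$
Hence $\|DS\|_*^2\lesssim n\delta^2$ by (\ref{orth}), and (\ref{conc}) yields $\P(S\leq n/10)\leq e^{-n/(C\delta^2)}$. We make this less than $8^{-dn}$ by choosing first $\Lambda$ and then $K$.

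The terms of $S$ lie in $[0,1]$. So if $S>n/10$, at least $n/20$ of them are not less than $\frac1{20}$. The corresponding indices are good for $x$.
\end{proof}

\subsection{The Cauchy property}

\begin{proposition}\label{cauchy}
For every $t>0$ one has $\Var H(t,0)\to0$ when $\e,\e'\to0$.
\end{proposition}

\begin{proof}
By scaling we may take $t=1$. Constants in this proof may depend on $\eta$, but not on $n$, $\e$ or $\e'$.

Let $\mathcal Z=2^{-n}\mathbb Z^d\cap B(0,d2^{n+1})$. This set has $O(4^{dn})$ points. Let $\Omega_n$ be the event that $R_1(0)\leq n$ and that every $x\in\mathcal Z$ has at least $n/20$ good indices. Propositions \ref{max} and \ref{good} give $\P(\Omega_n^c)\lesssim1/n$.

Fix a realization of $X$ in $\Omega_n$. Let $b$ be an independent Brownian motion, with law $\mathbf P$ and expectation $\mathbf E$. Define a diffusion running backward in time by
$$
Y_t=-e_1\int_t^1\bar u(r,Y_r)dr+\sqrt2\,b_{1-t},\qquad s_n\leq t\leq1 .
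$$
Put $Y^*=1+\sup|Y_t|$. By (\ref{ptw}), $Y^*\lesssim n^2(Y^*)^{1/10}+\sup_{[0,1]}|b|$. Therefore
\begin{equation}\label{Ystar}
\mathbf E(Y^*)^2\lesssim n^6 .
\end{equation}
Let $T=s_j$, where $j$ is the smallest index in $\{1,\ldots,n\}$ with $H(s_j,Y_{s_j})\leq c+\eta$. On the event $\mathcal N$ that there is no such index, put $T=s_n$. We claim that for some $\gamma>0$
\begin{equation}\label{nostop}
\mathbf P(\mathcal N)\lesssim e^{-\gamma n}.
\end{equation}

For a constant $L$, let $E_j$ be the event that $j$ is good for some $x\in\mathcal Z$ with $|Y_{s_{j-1}}-x|\leq L\sqrt{s_j}$. It is determined by $Y_{s_{j-1}}$. We first show that for suitable $L$ many of these events occur.

Let $\sqrt{s_j}\,o_j$ and $\sqrt{s_j}\,O_j$ be the oscillations of $t\mapsto b_{1-t}$ on $[s_j,s_{j-1}]$ and on $[s_n,s_{j-1}]$, respectively. The $o_j$ are independent and identically distributed, with Gaussian tails. Also $O_j\leq\sum_{i=j}^n2^{j-i}o_i$. So for some $C_1$ we have $\sum_jO_j\leq C_1n$ outside an event of probability $e^{-n}$. In that case $O_j>40C_1$ for at most $n/40$ indices.

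By (\ref{Ystar}), $|Y_{s_n}|\leq2^n$ outside another exponentially unlikely event. Then there is $x\in\mathcal Z$ with $|Y_{s_n}-x|\leq\sqrt d\,2^{-n}$. At least $n/40$ indices are good for this $x$ and satisfy $O_j\leq40C_1$. For such an index put
$$
\Gamma=s_j^{-1/2}\sup_{s_n\leq t\leq s_{j-1}}|Y_t-x| .
$$
Estimate (\ref{ptw}), centered at $(s_{j-1},x)$, gives $\Gamma\lesssim1+C_1+\Lambda^2(1+\Gamma)^{1/10}$. Hence $\Gamma\leq L$ for a constant $L$, which we now fix. Thus at least $n/40$ of the events $E_j$ occur, except with exponentially small probability.

Now suppose that $E_j$ occurs, and let $x$ be a point as in its definition. By (\ref{ptw}), $|\bar u|\lesssim s_j^{-1/2}$ on $[s_j,s_{j-1}]\times B(x,(K+L+1)\sqrt{s_j})$. Consider the event that the path stays in this ball during this time interval and ends in
$$
B(x,K\sqrt{s_j})\cap\{H(s_j,\cdot)\leq c+\eta\}.
$$
Since $j$ is good for $x$, this event has probability bounded below for the process without drift. By Girsanov's theorem and the Cauchy--Schwarz inequality, its conditional probability for $Y$, given the path on $[s_{j-1},1]$, is at least some $p_0\in(0,1)$.

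Let $N_j$ be the number of events among $E_1,\ldots,E_j$ which occur. Multiply $(1-p_0)^{-N_j}$ by the indicator that $H(s_i,Y_{s_i})>c+\eta$ for all $1\leq i\leq j$. By the previous paragraph this product is a supermartingale. Hence $\mathbf P(\mathcal N,\ N_n\geq n/40)\leq(1-p_0)^{n/40}$, and (\ref{nostop}) follows.

By (\ref{H}) and It\^o's formula, $H(t,Y_t)-\int_t^1(\bar uz)(r,Y_r)dr$ is a martingale as $t$ decreases. It is a true martingale because, for fixed $\e$ and $\e'$, the gradient of $H$ grows at most polynomially. Put
$$
Z_n=\sup_y\frac{|H(s_n,y)-c|}{\jp y},\qquad\zeta_n=\sup_{s_n\leq t\leq1}\sup_y\frac{|z(t,y)|}{\jp y}.
$$
Optional stopping at $T$, together with (\ref{ptw}), (\ref{Ystar}) and (\ref{nostop}), gives on $\Omega_n$
\begin{equation}\label{stop}
H(1,0)\leq c+\eta+Cn^3e^{-\gamma n/2}Z_n+Cn^8\zeta_n .
\end{equation}

By (\ref{momJ}) we have $|c_j-\E H(s_j,0)|\lesssim1$. Since $|\partial_s\E H|\lesssim1/s$, it follows that $|c-\E H(s_n,0)|\lesssim n$. For $p>d$, estimate (\ref{momJ}) and Morrey's inequality on cubes of side $2^{-n}$ now give
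$$
\Lp{Z_n}\lesssim n+2^{dn/p}.
$$
Taking $p$ large, we see that the third term in (\ref{stop}) tends to zero in probability when $n\to\infty$, uniformly in $\e$ and $\e'$. For fixed $n$, the variances of the stationary Gaussian field $z$ and of its derivatives tend to zero uniformly on $[s_n,1]$ when $\e,\e'\to0$. So $\zeta_n\to0$ in probability.

The same argument applies to $-H$, with $-c_j$ and $-c$ in place of $c_j$ and $c$. Therefore
$$
\lim_{n\to\infty}\limsup_{\e,\e'\to0}\P\big(|H(1,0)-c|>2\eta\big)=0 .
$$
Here $c=c(n,\e,\e')$ is deterministic and $\eta$ is arbitrary. By (\ref{momJ}), $H(1,0)-\E H(1,0)$ is bounded in $\mathbb L_4$. Hence its variance tends to zero.
\end{proof}

\subsection{Convergence of solutions}

\begin{proof}[Proof of Theorem \ref{mainA}]
For $\varphi\in C_0^\infty(\R^d)$ and $t>0$, (\ref{H}) gives
$$
\int\varphi\,(u-u')(t)=\int\varphi\,z(t)-\int\partial_1\varphi\,\big(H(t)-\E H(t)\big).
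$$
This tends to zero in $\mathbb L_2$ by Proposition \ref{cauchy}. By (\ref{ptw}) and interior regularity, every $C^k$ norm of $u^\e$ on a compact subset of $(0,\infty)\times\R^d$ is bounded in probability. Consequently $u-u'\to0$ in probability in $C^\infty((0,\infty)\times\R^d)$. This proves convergence to a solution, and its independence of $\rho$.

By (\ref{pot}), the integral in (i), written for $u^\e$ and its data, equals
$$
-\int\partial_1\varphi\,\big(J(t)-\E J(t)\big).
$$
Since $|\partial_1\varphi|\lesssim k_1$, we can apply (\ref{SG}) and (\ref{DJ}) with $s=t$ and $K=t^{-1/2}$. This gives the bound $t^{1/5}$, which passes to the limit.

The field $\mu u^\e(\mu^2t,\mu x)$ has the law of $u^{\e/\mu}$. Together with Proposition \ref{max} this proves (ii).

Finally, suppose that $u(t,\cdot)$ is Gaussian for some $t$. Then $\partial_1u(t,x)$ is a centered Gaussian variable which is at most $1/t$, so it vanishes. By (ii) it vanishes for all $t$. By (i) we get $\partial_1X=0$, which is false. This proves (iii).
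\end{proof}

\section{Stochastic estimates in the case $\lambda>0$}\label{estB}

From now on $\lambda>0$. After multiplying $u$ by a constant and rescaling space, time and $X$, we may assume that $\lambda=1$ and $\e=1$. We have to study the limit $t\to\infty$. Constants may depend on $d$, $\beta$, $g$ and $\rho$.

Comparison with the ordinary differential equation gives
\begin{equation}\label{cdfi}
|u(t,x)|\leq(2t)^{-1/2}.
\end{equation}
Put $\tau=\log t$ and $m(t)=\E W_0(t)$. Integrating (\ref{lin}) and using stationarity we find
\begin{equation}\label{dm}
\partial_tW_y=-3\int u^2q_y\,dx,\qquad m'=-3\,\E(u^2M).
\end{equation}
In this section we bound $u$ from above and from below in terms of $m$, and we show that $m$ decays slowly.

\subsection{Estimates for the linearization}

\begin{lemma}\label{kern}
One has $q_y(t,x)\lesssim W_y(t)k_t(x-y)$ for all $t$, $x$ and $y$. If $|x-y|\leq\sqrt t$, then also $q_y(t,x)\gtrsim W_y(t)t^{-d/2}$.
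\end{lemma}

\begin{proof}
Let $\nu_t=q_y(t,y+\cdot)/W_y(t)$. By (\ref{cdfi}), the coefficients of (\ref{lin}) on $[t,2t]$ are bounded after parabolic rescaling, and $W_y(2t)\geq W_y(t)/3$. Aronson's two--sided Gaussian bounds for equations with bounded coefficients \cite{Ar} give
\begin{equation}\label{aron}
C^{-1}G_{t/C}*\nu_t\leq\nu_{2t}\leq CG_{Ct}*\nu_t .
\end{equation}
Let $I(t)=\int e^{|x|/\sqrt t}\nu_t$. Then (\ref{aron}) and Jensen's inequality imply $I(2t)\lesssim I(t)^{1/\sqrt2}$.

When $t\to0$ we have $W_y(t)\to1$, and by (\ref{cdfi}) the drift displaces the diffusion by at most $C\sqrt t$. Hence $\limsup_{t\to0}I(t)\lesssim1$. Iterating, we obtain $I(t)\lesssim1$ for all $t$. Both claims now follow from (\ref{aron}).
\end{proof}

\begin{lemma}\label{twoside}
For $s\leq t$ and $\phi\in\{k_t,G_t\}$,
\begin{gather}
\Lp{\phi*W(s)-m(s)}\lesssim\sqrt{s/t},\label{avW}\\
t\Lp{u(t,x)}^2+\Lp{M(t,x)}\lesssim m(s)+\sqrt{s/t}.\label{upu}
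\end{gather}
For $t\geq1$,
\begin{equation}\label{lowu}
t\,\E u(t,x)^2\gtrsim m(t)^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $W_y(s)=h(0,y)$, where $h$ solves the backward equation adjoint to (\ref{lin}) with $h(s)=1$. Here $0\leq h\leq1$, and $|\nabla h(r)|\lesssim r^{-1/2}$ by (\ref{cdfi}) and parabolic regularity. Therefore
\begin{equation}\label{DW}
\begin{split}
|DW_y(s)(z)|&=\Big|\int_0^s\!\!\int q_yq_z(\beta\partial_1h-6uh)\,dxdr\Big|\\
&\lesssim\int_0^s(k_r*k_r)(y-z)\frac{dr}{\sqrt r}.
\end{split}
\end{equation}
The last expression has integral $2\sqrt s$ in $z$, and $\|\phi\|_*\lesssim t^{-1/2}$. So (\ref{SG}) gives (\ref{avW}).

By Lemma \ref{kern} and (\ref{wt}), both $t\|Du(t,x)\|_*^2$ and $M(t,x)$ are bounded by a multiple of $(k_t*W(t))(x)$. Since $W(t)\leq W(s)$, estimate (\ref{upu}) follows from (\ref{sym}), (\ref{SG}) and (\ref{avW}).

Finally, $\E q_y(t,x)\gtrsim m(t)t^{-d/2}$ for $|x-y|\leq\sqrt t$. Thus $\E Du(t,x)$ is nonnegative and has mass $\gtrsim m(t)$ in a ball of radius $C\sqrt t$. Now (\ref{low}) gives (\ref{lowu}).
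\end{proof}

\subsection{The running coupling constant}

\begin{proposition}\label{run}
For large $t$ one has $\tau^{-2}\lesssim m(t)\lesssim\tau^{-1/5}$, the function $m^{-1/2}$ is $1$--Lipschitz in $\tau$, and
\begin{equation}\label{upm}
t\Lp{u(t,x)}^2+\Lp{M(t,x)}\lesssim m(t).
\end{equation}
\end{proposition}

\begin{proof}
Let $A(r)$ be the average of $ru(r)^2$ over $B(0,\sqrt r)$, and let $Z=\int_1^tA(r)dr/r$. By (\ref{dm}) and Lemma \ref{kern}, $W_0(t)\leq e^{-Z/C}$. Since $m$ decreases, (\ref{lowu}) gives $\E Z\gtrsim m(t)^2\tau$.

By (\ref{cdfi}) and Lemma \ref{kern} we have $|DA(r)|\lesssim\sqrt r\,k_r$, and so $\|DA(r)\|_{(r)}\lesssim1$. Hence $\Var Z\lesssim\tau$ by (\ref{SG}) and (\ref{orth0}). Chebyshev's inequality yields
$$
m\leq e^{-m^2\tau/C}+\frac C{m^4\tau}.
$$
This implies $m\lesssim\tau^{-1/5}$.

Regard $f=m^{-1/2}$ as a function of $\tau\geq0$, and put
$$
n(\tau)=\min_{0\leq\sigma\leq\tau}\big(f(\sigma)+\tau-\sigma\big).
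$$
Then $n\leq f$, $n\leq f(0)+\tau$ and $n\to\infty$. For large $\tau$ we also have $f(\tau-n/2)\geq n/2$. So (\ref{upu}) with $s=te^{-n/2}$ gives
\begin{equation}\label{upn}
t\Lp{u(t,x)}^2+\Lp{M(t,x)}\lesssim n^{-2}.
\end{equation}
By (\ref{dm}) it follows that $df/d\tau\lesssim f^3n^{-4}$.

There are arbitrarily large $\tau$ with $f=n$. Otherwise $n-\tau$ would be eventually constant, and (\ref{upn}) would give $\int_0^\infty\E u^2dt<\infty$. But Jensen's inequality, (\ref{dm}) and Lemma \ref{kern} show that
$$
\log m(t)\geq\E\log W_0(t)\geq-C\int_0^t\E u(r,0)^2dr ,
$$
so $m$ would not tend to zero.

At every sufficiently large $\tau$ with $f=n$ we have $df/d\tau\lesssim1/n$, and so $df/d\tau<1$. Then $f=n$ also on an interval to the right of this point. Hence $f=n$ on a half--line, and all the remaining claims follow.
\end{proof}

\section{Convergence in the case $\lambda>0$}\label{convB}

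In this section we show that $u(t)$ is close to a Gaussian field. Then we derive a differential equation for its variance, and deduce Theorem \ref{mainB} and Corollary \ref{front}.

\subsection{Gaussian approximation}

For large $t$ put
$$
\ell=(\log\tau)^2,\qquad t_i=t\exp(-2^{-i}\ell),\qquad s=t_0,\qquad m=m(t).
$$
We call a quantity \emph{negligible} if it is $O(\tau^{-N})$ for every $N$. For example, the ratios $t_i/t_{i+1}$ are negligible. By Proposition \ref{run}, $m(r)=m(1+o(1))$ uniformly for $r\in[s,t]$. Let $L(r)=G_{r-s}*u(s)$.

\begin{lemma}\label{gauss}
There is $v=v(t)\geq0$ such that each joint moment of the field $\sqrt rL(r,\sqrt r\,\cdot)$ differs negligibly from the same moment of $\sqrt v\,\Psi$. This holds uniformly in the points and in $r\in[t_1,t]$.

If $d\geq3$, then $v=a_0m(s)^2$ with $a_0=g^2\|G_1\|_*^2$, and $\sqrt rL(r,\sqrt rx)-\sqrt v\,\Psi_r(x)$ is negligible in $\mathbb L_p$.
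\end{lemma}

\begin{proof}
Let first $d\geq3$. Since $q_y(s)\lesssim k_s(\cdot-y)$, we have
\begin{equation}\label{freeze}
(G_{r-s}*q_y(s))(x)=W_y(s)G_r(x-y)+O\big(\sqrt{s/r}\,k_r(x-y)\big).
\end{equation}
The variable $L(r,x)-m(s)(G_r*u(0))(x)$ is centered. Up to the error term in (\ref{freeze}), its derivative is $f(y)=(W_y(s)-m(s))G_r(x-y)$. By (\ref{cov}) and (\ref{DW}),
$$
|{\rm Cov}(W_y(s),W_{y'}(s))|\lesssim\min\{1,s|y-y'|^{-2}\}\leq s^{1/4}|y-y'|^{-1/2}.
$$
Hence $r\,\E\|f\|_*^2\lesssim(s/r)^{1/4}$. Since $r\|f\|_*^2\lesssim1$, all moments of $r\|f\|_*^2$ are negligible. The claim follows from (\ref{SG}), because replacing $u(0)$ by $gX$ in $\sqrt rG_r*u(0)$ causes a negligible error.

Now let $d=2$. Let $\tilde u(y)$ be the conditional expectation of $u(s,y)$ given the white noise in $B(y,\ell^2\sqrt s)$. Applying (\ref{SG}) to the noise outside this ball, we get
$$
\Lp{u(s,y)-\tilde u(y)}\lesssim s^{-1/2}e^{-\ell^2/C}.
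$$
So we may replace $u(s)$ by $\tilde u$ in the definition of $L$.

The field $\tilde u$ is stationary, centered and bounded by $s^{-1/2}$. Its range of dependence is $2\ell^2\sqrt s$. Hence its $j$th joint cumulant vanishes unless all the points lie within distance $2j\ell^2\sqrt s$ of each other. The $j$th cumulants of $\sqrt r\,G_{r-s}*\tilde u$ are therefore $O(\ell^{4j}(s/r)^{j/2-1})$, which is negligible for $j\geq3$.

Let $\tilde C$ be the covariance function of $\tilde u$. The second cumulant is
$$
r(G_{2(r-s)}*\tilde C)(\sqrt rx)=G_2(x)\int\tilde C+O\big(\ell^6\sqrt{s/r}\big).
$$
Thus the claim holds with $v=\frac1{8\pi}\int\tilde C$.
\end{proof}

\begin{proposition}\label{close}
One has $v\gtrsim m^2$ and
$$
\sqrt t\,\Lp{u(t,x)-L(t,x)}\lesssim\tau^{-1/21}\sqrt v .
$$
\end{proposition}

\begin{proof}
For $r\in[t_1,t]$ the Duhamel formula gives
\begin{equation}\label{duh}
L(r)-u(r)=\int_s^rG_{r-\theta}*u(\theta)^3d\theta+\frac\beta2\int_s^r\partial_1G_{r-\theta}*u(\theta)^2d\theta .
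\end{equation}
Both integrands are centered. For $\theta\leq r/2$, Lemma \ref{kern} gives
$$
\big(G_{r-\theta}+\sqrt r\,|\nabla G_{r-\theta}|\big)(x-z)\,q_y(\theta,z)\lesssim k_r(x-y)\,W_y(s)\,k_{16\theta}(y-z).
$$
So the derivative of the first integrand, and $\sqrt r$ times the derivative of the second, are bounded by a multiple of $k_r(x-y)W_y(s)F(y)$. Here $F=k_{16\theta}*u(\theta)^2$ in the first case and $F=k_{16\theta}*|u(\theta)|$ in the second. By (\ref{wt}) and the inequality $W\leq1$,
$$
\|k_r(x-\cdot)W(s)F\|_*\lesssim r^{-1/2}\,(k_r*W(s))(x)^{1/4}\,(k_r*F^4)(x)^{1/4}.
$$
By (\ref{avW}), $\Lp{k_r*W(s)}\lesssim m$.

We estimate the part $\theta\leq r/2$ of (\ref{duh}) by (\ref{SG}) and the last two bounds. The part $\theta\geq r/2$ is estimated by Minkowski's inequality. In view of (\ref{upm}), the first integral has norm $\lesssim r^{-1/2}\ell m^{5/4}$.

For the second integral, suppose that $\sqrt\theta\,\Lp{u(\theta)}\lesssim N_i$ for all $p$ and all $\theta\in[t_i,t]$, and let $r\in[t_{i+1},t]$. The times $\theta\geq t_i$ contribute $\lesssim r^{-1/2}m^{1/4}N_i$. The times $\theta<t_i$ contribute $\lesssim r^{-1/2}\sqrt{t_i/r}$, and the last factor is negligible. Hence
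\begin{equation}\label{iter}
\sqrt r\,\Lp{u(r)-L(r)}\lesssim\ell m^{5/4}+m^{1/4}N_i,\qquad r\in[t_{i+1},t].
\end{equation}

By (\ref{upm}) we can take $N_0=m^{1/2}$. Then Lemma \ref{gauss} and (\ref{iter}) allow us to take successively $N_1=\sqrt v+m^{3/4}$ and $N_2=\sqrt v+m$. A third application of (\ref{iter}) gives
$$
\sqrt t\,\Lp{u(t)-L(t)}\lesssim\ell m^{1/4}(\sqrt v+m).
$$
By Proposition \ref{run}, $\ell m^{1/4}\lesssim\tau^{-1/21}$. Combining this with (\ref{lowu}) we get $m\lesssim\sqrt v+o(m)$. Both claims follow.
\end{proof}

\subsection{The asymptotics of the variance}

\begin{proof}[Proof of Theorem \ref{mainB}]
We first show that $6\tau v\to1$.

Let $d\geq3$. The function $M$ solves the equation in (\ref{lin}) with initial value $1$. The Duhamel formula on $[s,t]$ and (\ref{upm}) give
$$
\|M(t)-G_{t-s}*M(s)\|_{\mathbb L_2}\lesssim\ell m^2+m^{3/2}.
$$
By (\ref{freeze}) and (\ref{avW}), $G_{t-s}*M(s)-m(s)$ is negligible in $\mathbb L_2$. Thus $M(t)=m+o(m)$ in $\mathbb L_2$. Now (\ref{dm}), Lemma \ref{gauss} and Proposition \ref{close} yield
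$$
\frac{dm}{d\tau}=-(3+o(1))\,a_0m^3 .
$$
Therefore $6\tau a_0m^2\to1$, as required.

Let $d=2$, and put $\Sigma(t)=\int\E[u(t,0)u(t,x)]dx$. By (\ref{cov}), (\ref{cdfi}) and Lemma \ref{kern}, for $j=1,2,3$ and $t\geq1$,
\begin{equation}\label{tail}
|{\rm Cov}(u(t,0)^j,u(t,x))|\lesssim t^{(1-j)/2}(k_t*k_t)(x).
\end{equation}
So when we differentiate $\Sigma$ using (\ref{eq}), the terms with spatial derivatives integrate to zero. This leaves
$$
\Sigma'(t)=-2\int\E[u(t,0)^3u(t,x)]dx .
$$
By Lemma \ref{gauss} and Proposition \ref{close}, uniformly in $x$,
\begin{align*}
t\,\E[u(t,0)u(t,x)]&=v\big(e^{-|x|^2/8t}+O(\tau^{-1/21})\big),\\
t^2\,\E[u(t,0)^3u(t,x)]&=v^2\big(3e^{-|x|^2/8t}+O(\tau^{-1/21})\big).
\end{align*}
We use these formulas for $|x|\leq\ell\sqrt t$, and (\ref{tail}) for the other $x$. Since $v\gtrsim\tau^{-4}$, we obtain
$$
\Sigma=(8\pi+o(1))v,\qquad\frac{d\Sigma}{d\tau}=-(48\pi+o(1))v^2 .
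$$
Hence $d\Sigma^{-1}/d\tau\to3/(4\pi)$, and again $6\tau v\to1$.

Lemma \ref{gauss} and Proposition \ref{close} now give the convergence of moments in (\ref{limB}), as well as the last assertion of the theorem.

It remains to prove tightness. By (\ref{cdfi}) and interior regularity, $u$ solves a linear equation whose coefficients are bounded with all derivatives after parabolic rescaling. Interior estimates for this linear equation give, for $t\geq2$ and $j\geq0$,
\begin{equation}\label{grad}
\Lp{\nabla^ju(t,x)}\lesssim t^{-(j+1)/2}(\log t)^{-1/2}.
\end{equation}
Thus the fields in (\ref{limB}) are tight in $C(\R^d)$.
\end{proof}

\subsection{Formation of fronts}

\begin{proof}[Proof of Corollary \ref{front}]
Let $u=u^\e$ solve (\ref{eq}) with $\beta=0$ and $\lambda=1$. Write $w=w^\e$, $T=T_\e$ and $l=\log\e^{-2}$, so that $e^{2T}=6Tl$.

The function $U=e^{-r}w(r)$ solves $\partial_rU=\Delta U-e^{2r}U^3$, to which Lemma \ref{smooth} applies with the same proof. We have
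$$
(\partial_r-\Delta)(U-u)=-e^{2r}(U^3-u^3)-(e^{2r}-1)u^3 .
$$
The first term on the right is dissipative, so
$$
|U-u|(r)\leq\int_0^r(e^{2\theta}-1)\,G_{r-\theta}*|u(\theta)|^3d\theta .
$$
We use (\ref{cdfi}) for $\theta\leq\e$, and Theorem \ref{mainB} for $\theta\geq\e$. For $1\leq r\leq T$ this gives
$$
\|(U-u)(r,x)\|_{\mathbb L_2}\lesssim e^{2r}(rl)^{-3/2}.
$$
Fix $a>|t|$ and put $f=e^{T-a}u(T-a)$. For small $\e$ we conclude that
$$
\|w(T-a,x)-f(x)\|_{\mathbb L_2}\leq Ce^{-3a},
$$
with $C$ independent of $a$. By Theorem \ref{mainB}, $f(\sqrt T\,\cdot)\to e^{-a}\Psi$ in law. By (\ref{grad}), $\nabla f$ and $\nabla^2f$ tend to zero in $\mathbb L_4$.

Let $\Phi_r(y)=e^ry\,(1+(e^{2r}-1)y^2)^{-1/2}$ be the flow of $\dot y=y-y^3$. Its first two derivatives in $y$ are bounded for $0\leq r\leq a+t$. So $\Phi_r(f)$ solves the equation for $w$ up to the error $\Delta\Phi_r(f)$, which tends to zero in $\mathbb L_2$ uniformly in these $r$. Since the derivative of $y-y^3$ is at most $1$, the comparison principle gives
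$$
\limsup_{\e\to0}\|w(T+t,x)-\Phi_{a+t}(f(x))\|_{\mathbb L_2}\leq Ce^{t-2a}.
$$
By stationarity this is uniform in $x$. When $a\to\infty$, the right hand side tends to zero and $\Phi_{a+t}(e^{-a}\Psi)$ tends to the field in the statement.
\end{proof}

\end{document}
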